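\documentclass[a4paper,12pt]{amsart}
\usepackage[hmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Lcal}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\spn}{span}

\title[Large values of both signs]{Large values of both signs in the circle problem and in Vorono\"i series with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

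\begin{document}
\begin{abstract}
We prove that the error term in the Gauss circle problem is $\Omega_\pm(x^{1/4}(\log x)^\kappa)$ for every $\kappa<(3-\sqrt5)/4=0.19098\ldots$. The proof makes no assumption on the signs of the coefficients in Vorono\"i's formula. It therefore gives the same gain for sums of Fourier coefficients of Hecke eigenforms, for every non-zero combination of the divisor error terms $\Delta(x/a)$, and for the convolutions of periodic multiplicative functions studied by Aymone, Maiti, Ramar\'e and Srivastav. The two ingredients are a resonator built from the entropy of a random walk and a singly exponential independence theorem for square roots.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result and background}
A question that goes back to Hardy asks how large, in each direction, the error terms
\[
P(x)=\sum_{n\le x}r(n)-\pi x,\qquad \Delta(x)=\sum_{n\le x}\tau(n)-x\log x-(2\gamma-1)x
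\]
can be. For each of them, one direction is accessible because the coefficients $r(n)$ and $\tau(n)$ are non-negative. Hardy \cite{Hardy} showed that $P(x)=\Omega_-((x\log x)^{1/4})$ and $\Delta(x)=\Omega_+((x\log x)^{1/4}\log\log x)$. After the work of Hafner \cite{Hafner} and Soundararajan \cite{Sound}, these bounds were brought to their conjectured order by Lamzouri \cite{Lamzouri}.

Much less is known when positivity does not help. In the opposite directions, the strongest results recorded in \cite{Lamzouri} are those of Corr\'adi and K\'atai \cite{CK} from 1967. For $\Delta$ they read
\begin{equation}\label{CK}
\Delta(x)=\Omega_-\Bigl(x^{1/4}\exp\bigl(c(\log\log x)^{1/4}(\log\log\log x)^{-3/4}\bigr)\Bigr),
\end{equation}
and there is a corresponding $\Omega_+$ bound for $P$. Hafner and Ivi\'c \cite{HI} gained a factor of the same shape for cusp forms. This factor is smaller than every power of $\log x$.

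Coefficients of both signs also arise in the work of Aymone, Maiti, Ramar\'e and Srivastav \cite{AMRS}, which is our starting point. They showed by a mean square computation that the functions $\Delta(x/a)$ cannot cancel one another, and deduced an $\Omega(x^{1/4})$ bound for certain Dirichlet convolutions.

We gain a power of $\log x$, with both signs, in all these problems. Put
\[
\kappa_0=\frac{3-\sqrt5}{4}=0.19098\ldots
\]

\begin{theorem}\label{main}
Let $\kappa<\kappa_0$.
\begin{enumerate}
\item[(a)] $P(x)=\Omega_\pm(x^{1/4}(\log x)^\kappa)$.
\item[(b)] If $\sum a(n)e(nz)$ is a normalized Hecke cusp form of weight $k$ for $\mathrm{SL}_2(\ZZ)$, then $\sum_{n\le x}a(n)=\Omega_\pm(x^{k/2-1/4}(\log x)^\kappa)$.
\item[(c)] If $M$ is a positive integer and the real numbers $(c_a)_{a|M}$ are not all zero, then $\sum_{a|M}c_a\Delta(x/a)=\Omega_\pm(x^{1/4}(\log x)^\kappa)$.
\end{enumerate}
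\end{theorem}

The class considered in \cite{AMRS} consists of the multiplicative $f$ for which there is a period $M$ with two properties: $f(p^k)=f(p^a)$ whenever $p^a\|M$ and $k\ge a\ge0$, and $\sum_{k\ge0}f(p^k)p^{-k}=0$ for some $p|M$.

\begin{corollary}\label{conv}
If $f_1$ and $f_2$ are in this class and $\kappa<\kappa_0$, then
\[
\re\sum_{n\le x}(f_1\ast f_2)(n)=\Omega_\pm(x^{1/4}(\log x)^\kappa).
\]
\end{corollary}

These are all cases of the next theorem, whose hypotheses involve only the absolute values of the coefficients.

\begin{theorem}\label{general}
Let $(b_n)$ be complex numbers and $q$ a positive integer. Suppose that for every $\epsilon>0$:
\begin{enumerate}
\item[i.] $b_n\ll_\epsilon n^\epsilon$;
\item[ii.] for infinitely many integers $N$, at least $N^{1-\epsilon}$ squarefree $N^\epsilon$-smooth integers $n\in(N,2N]$ satisfy $|b_{qn}|\ge N^{-\epsilon}$.
\end{enumerate}
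Then, for every $\kappa<\kappa_0$,
\[
\limsup_{Y\to\infty}\frac1{(\log Y)^\kappa}\max_{Y\le t\le7Y}\re\sum_{n\le Y^2}\frac{b_n}{n^{3/4}}e(t\sqrt n)=\infty.
\]
\end{theorem}

\begin{example}
The theorem applies to every sequence of signs $b_n=\pm1$.
\end{example}

\begin{remark}
One expects the same results with $1/4$ in place of $\kappa_0$, and we do not reach this. The whole loss comes from the length of the range of scales required in Theorem~\ref{roots} below.
\end{remark}

\subsection{The proof in the large}
Call a finite set $B\subset\RR$ \emph{$\omega$-dissociated} if $|\sum_{b\in B}\varepsilon_bb|\ge\omega$ for every non-zero $\varepsilon\in\{-1,0,1\}^B$. Say that a real number is \emph{$\omega$-spanned} by $B$ if it lies within $\omega$ of a sum $\sum_{b\in B}\varepsilon_bb$ with $\varepsilon\in\{-1,0,1\}^B$. A maximal $\omega$-dissociated subset of a finite set $\omega$-spans all its elements.

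Suppose that the frequencies $\sqrt n$, $n\asymp N$, can be split into $e^{-s}$-dissociated sets of size $K$. A Riesz product on one of these sets suggests a value of size $KN^{-3/4}$ at some $t\le e^{O(s)}$. For random coefficients, Sudakov's minoration predicts the larger value $\sqrt{KN}\,N^{-3/4}$; compare the theory of $p$-Rider sets in \cite{LQR}. In Section~\ref{large} we obtain this larger value, up to $N^{o(1)}$, for all coefficients and with a prescribed sign.

So, if Theorem~\ref{general} fails, then for each $s$ most of the numbers $\sqrt n$ are $e^{-s}$-spanned by about $s^{2\kappa}\sqrt N$ of them. This number is smaller than both $s$ and $N$ when
\[
N^{1/(2-4\kappa)}<s<N^{1/(4\kappa)}.
\]
We show that such a compression cannot persist while $s$ grows by a factor $\sqrt N$. This gives a contradiction when $\frac1{4\kappa}-\frac1{2-4\kappa}>\frac12$, that is, when $\kappa<\kappa_0$.

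\subsection{A byproduct on square roots}
The effective lower bounds for a non-zero integer combination of $K$ square roots are doubly exponential in $K$; see Aymone, Figueredo, Iyer and T\'afula \cite{AFIT}. Bounds of this kind are the reason for the shape of \eqref{CK}. We get a singly exponential result by considering many relations at once.

\begin{theorem}\label{roots}
Fix $0<\delta<1$ and let $N$ be sufficiently large. Let $S\subset[1,2N]$ be a set of squarefree $N^{\delta/2}$-smooth integers. Let $1\le s_0\le N$, $s_j=2^js_0$ and $h=\lceil\frac12\log_2N\rceil$. Then there are no non-empty sets $B_0,\dots,B_h\subset\RR$ with
\[
|B_j|\le N^{-\delta}\min(s_j,|S|)
\]
such that $\sqrt n$ is $e^{-s_j}$-spanned by $B_j$ for all $n\in S$ and $0\le j\le h$.
\end{theorem}

The proof follows the pattern of Schneider's transcendence method in several variables \cite{Wald}, and it uses all the scales $s_j$ together, as Gel'fond's criterion does. The key observation is that, for integers $y_n$, the linear form $\sum\sqrt n\,X_n$ takes an integer value at \emph{every} Galois conjugate of the point $(y_n/\sqrt n)_n$. A second moment over the conjugates, a device also used in \cite{AFIT}, shows that these integers are usually small.

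\section{Notation}
\subsection{Asymptotic notation}
For $g>0$, the relation $f=\Omega_+(g)$ means $\limsup f/g>0$, the relation $f=\Omega_-(g)$ means $\liminf f/g<0$, and $f=\Omega_\pm(g)$ means that both hold. In the proofs $N$ is a large integer, $o(1)$ refers to $N\to\infty$, and implied constants may depend on the fixed data $\delta$, $q$ and $(b_n)$. We write $\log_2$ for the logarithm to base $2$.

\subsection{Other notation}
An integer is $y$-smooth if it has no prime factor above $y$. We put $e(x)=e^{2\pi ix}$ and $\widehat\Psi(t)=\int_\RR\Psi(u)e(-tu)\,du$. For $\Psi\in L^2(\RR)$, Plancherel's theorem gives
\begin{equation}\label{planch}
\int e(\lambda t)|\widehat\Psi(t)|^2dt=\int\Psi(u+\lambda)\overline{\Psi(u)}\,du.
\end{equation}
The Euclidean norm of a vector is $|\cdot|$. For a polynomial $Q$, we let $\|Q\|$ be the sum of the absolute values of its coefficients.

\section{Entropy auxiliaries}\label{entropy}
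Let $(\lambda_n)_{n\in S}$ be a finite family of distinct positive numbers, and let $T,\theta>0$. Take independent random variables $U$ and $(N_n)_{n\in S}$, where $U$ has density $\frac T2e^{-T|u|}$ and each $N_n$ is Poisson of mean $\theta$. Let $\rho$ be the density of $U+\sum_nN_n\lambda_n$, and put
\[
\psi=\sqrt\rho,\qquad v_n(u)=\frac{\psi(u-\lambda_n)}{\psi(u)},\qquad v=(v_n)_{n\in S}.
\]
Since $\rho$ is a mixture of translates of the density of $U$, the function $\log\rho$ is $T$-Lipschitz. Hence $|\log v_n|\le T\lambda_n/2$, and almost everywhere
\begin{equation}\label{lip}
|\psi'|\le T\psi,\qquad |v_n'|\le Tv_n.
\end{equation}
We need to bound the two quantities
\[
E_n=\int\rho(u)\,|v(u+\lambda_n)-v(u)|^2du,\qquad A_n=\int\psi(u+\lambda_n)\psi(u-\lambda_n)\,du.
\]
The first bound comes from differentiating the entropy twice, as in the Bakry--\'Emery method; see \cite{CDP} for jump processes.

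\begin{lemma}\label{energy}
For every $\theta_0>0$ there is $\theta\in[\theta_0,2\theta_0]$ for which
\[
\sum_{n\in S}E_n\le\frac{|S|}{\theta_0}\log\Bigl(1+\frac1{\theta_0}\Bigr).
\]
\end{lemma}
\begin{proof}
Let $r_n=v_n^2$ and $I(\theta)=\sum_n\int\rho\,r_n\log r_n$. As $\int\rho\,r_n=1$, Jensen's inequality gives $I\ge0$. Moreover $r_n(u)$ is the conditional expectation of $N_n/\theta$ given that $U+\sum N_m\lambda_m=u$. Therefore
\[
\int\rho\,r_n\log r_n\le\EE\Bigl(\frac{N_n}\theta\log\frac{N_n}\theta\Bigr)=\EE\log\frac{N_n+1}\theta\le\log\Bigl(1+\frac1\theta\Bigr).
\]

We have $\partial_\theta\rho(u)=\sum_m(\rho(u-\lambda_m)-\rho(u))$. The functions $\log r_n$ are bounded uniformly in $\theta$, so we may differentiate under the integral sign. After a change of variables this gives
\[
-I'(\theta)=\sum_{m,n\in S}\int\rho(u)\Bigl(r_n(u)\log\frac{r_n(u)}{r_n(u+\lambda_m)}-r_n(u)+r_n(u+\lambda_m)\Bigr)du.
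\]
Since $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, we get $-I'(\theta)\ge\sum_mE_m$. The mean value theorem on $[\theta_0,2\theta_0]$ finishes the proof.
\end{proof}

The second bound is a form of Chang's lemma \cite{Chang}.

\begin{lemma}\label{affinity}
Let $|S|\le N$, $N^\delta\le K\le s$, $T=e^{2s}$ and $\theta\le2K/(|S|\log^2N)$. Suppose that $\{\lambda_n:n\in S\}$ is a disjoint union of $e^{-s}$-dissociated sets of size $K$. Then $\sum_nA_n\le|S|/8$ for large $N$.
\end{lemma}
\begin{proof}
By Markov's inequality, the event $\sum N_n\le K(\log N)^{-3/2}$ has probability $1-o(1)$. Conditioned on it, $U+\sum N_n\lambda_n$ has a density of the form
\[
\psi_0(u)^2=\sum_{j\le M}\pi_j\,\ell(u-u_j)^2,\qquad \ell(u)=\sqrt{T/2}\,e^{-T|u|/2},
\]
where $\psi_0\ge0$, $\sum\pi_j=1$ and $M\le(N+1)^{K(\log N)^{-3/2}}=e^{o(K)}$. Also $\|\psi-\psi_0\|_2^2\le\|\psi^2-\psi_0^2\|_1=o(1)$. So the probability measure $d\mu=|\widehat\psi_0|^2dt$ satisfies, by \eqref{planch},
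\[
A_n=\int\cos(4\pi\lambda_nt)\,d\mu+o(1).
\]

Let $B\subset S$ index one of the dissociated sets, and put
\[
R(t)=\prod_{n\in B}\Bigl(1+\frac1{10}\cos(4\pi\lambda_nt)\Bigr).
\]
This product is positive and its expansion has non-negative coefficients. The function $\psi_1=\sum\sqrt{\pi_j}\,\ell(\cdot-u_j)$ satisfies $\psi_1\ge\psi_0$ and $|\widehat\psi_1|^2\le M|\widehat\ell|^2$. We also have $\int\ell(u+2x)\ell(u)\,du=(1+T|x|)e^{-T|x|}$. Hence \eqref{planch} and dissociativity give
\[
\int R\,d\mu\le\int R|\widehat\psi_1|^2\le M\int R|\widehat\ell|^2\le M\bigl(1+2^K(1+e^s)\exp(-e^s)\bigr)\le2M.
\]
Thus $\int\log R\,d\mu\le o(K)$ by Jensen's inequality. Using $\log(1+x)\ge x-x^2$ for $|x|\le1/10$, we find $\sum_{n\in B}A_n\le(1/10+o(1))K$. Now sum over $B$.
\end{proof}

\section{Large values from dissociated frequencies}\label{large}

\begin{proposition}\label{resonance}
Fix a positive integer $q$ and $0<\delta<1$, and let $N$ be large. Let
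\[
F(t)=\re\sum_{1\le m<4qN}a_me(t\sqrt m),\qquad |a_m|\le N.
\]
Let $N^\delta\le K\le s$, and let $S\subset(N,2N]$ be a non-empty set of squarefree integers whose square roots form a disjoint union of $e^{-s}$-dissociated sets of size $K$. Suppose that $0<a\le|a_{qn}|\le2a$ for $n\in S$. Then, with $Y=e^{4s}$,
\[
\max_{2Y\le t\le6Y}\max(F(t),0)\ge aN^{-\delta}\sqrt{K|S|}-1.
\]
\end{proposition}
\begin{proof}
We use Section~\ref{entropy} with $\lambda_n=\sqrt{qn}$, $T=e^{2s}$, $\theta_0=K/(|S|\log^2N)$, and $\theta$ given by Lemma~\ref{energy}. Put
\[
\sigma=\sqrt{\theta_0}/\log N,\qquad \eta=\sigma N^{-\delta/2}.
\]
Since $\theta_0\ge1/N$, the two lemmas give
\begin{equation}\label{twobounds}
\sigma^2\sum_{n\in S}E_n=o(|S|),\qquad\sum_{n\in S}A_n\le|S|/8.
\end{equation}

\noindent\textit{The resonator.} Let $y$ be uniformly distributed on $[3Y,5Y]$, and define phases $\phi_n$ by $a_{qn}e(y\lambda_n)=|a_{qn}|e^{i\phi_n}$. Let $(g_n)_{n\in S}$ be standard Gaussians, independent of each other and of $y$. Set
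\[
w_n=\sigma g_n-\eta\sin\phi_n,\qquad\Psi(u)=\psi(u)\exp(i\,w\cdot v(u)).
\]
Then $|\widehat\Psi|^2dt$ is a random probability measure. By \eqref{lip} and $\|\psi v_n\|_2=1$, we have $\|\Psi'\|_2\le T(1+\sum|w_n|)$. As $Y=T^2$, the expected mass of $\{|t|>Y\}$ is $O(N^2/Y)$. Since $F\ll N^2$, it suffices to prove that
\begin{equation}\label{goal}
I:=\EE\int F(y+t)|\widehat\Psi(t)|^2dt\ge\frac{\eta a|S|}4-o(1).
\end{equation}

Write $d=d(m,u)=v(u+\sqrt m)-v(u)\in\RR^S$. Applying \eqref{planch} and averaging over the Gaussians, we get
\[
I=\re\sum_{m<4qN}\int\psi(u)\psi(u+\sqrt m)\,e^{-\sigma^2|d|^2/2}\,\EE\bigl(a_me(y\sqrt m)e^{-iX}\bigr)du,
\]
where $X=\eta\sum_nd_n\sin\phi_n$. Because $\int\psi(u)\psi(u+\sqrt m)\,du\le1$, the pairs $(m,u)$ with $\sigma|d|\ge\log N$ contribute $o(1)$. For all other pairs,
\begin{equation}\label{smallphase}
\eta|d|\le N^{-\delta/2}\log N.
\end{equation}

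\noindent\textit{The average over $y$.} Fix $L=2\lceil8/\delta\rceil$. A non-zero sum $\xi$ of at most $L+1$ numbers $\pm\sqrt m$, $m<4qN$, is an algebraic integer of bounded degree whose conjugates are $O(\sqrt N)$. Hence $|\xi|\ge N^{-O(1)}$ and $\EE\,e(y\xi)\ll\exp(-N^\delta)$. So only exact relations matter when we expand $\EE X^j$ and $\EE(e(y\sqrt m)X^j)$ for $j\le L$.

Square roots of distinct squarefree integers are linearly independent over $\QQ$. Thus the $\lambda_n$ are independent, and $\sqrt m$ is an integer combination of them only if $m=k^2qn$ with $n\in S$ and $k\ge1$. In that case $m<4qN$ forces $k=1$. Up to negligible errors, the moments of $X$ of order at most $L$, and the mixed moments with $m\in qS$, are therefore those obtained from independent uniform phases $\phi_n$. The mixed moments with $m\notin qS$ are negligible.

In particular $\EE X^L\ll N^{-4}$ by \eqref{smallphase}. The Taylor polynomial of $e^{-iX}$ of degree $L-1$ has error at most $X^L$. It follows that $\EE(a_me(y\sqrt m)e^{-iX})$ is $O(N^{-3})$ when $m\notin qS$, and that it equals
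\[
|a_{qn}|\,J_1(\eta d_n)\prod_{n'\ne n}J_0(\eta d_{n'})+O(N^{-3})
\]
when $m=qn$ with $n\in S$. Here $J_0$ and $J_1$ are Bessel functions.

\noindent\textit{The main term.} For $|x|\le1$, both $J_0(x)$ and $2J_1(x)/x$ lie in $[1-x^2/4,1]$. When $m=qn$, the definition of $v_n$ gives
\[
\psi(u)\psi(u+\lambda_n)\,d_n=\rho(u)-\psi(u+\lambda_n)\psi(u-\lambda_n).
\]
Consequently
\[
I=\frac\eta2\sum_{n\in S}|a_{qn}|\int\bigl(\rho(u)-\psi(u+\lambda_n)\psi(u-\lambda_n)\bigr)W_n(u)\,du+o(1),
\]
where $0\le W_n\le1$ and $W_n(u)\ge1-\sigma^2|d(qn,u)|^2$. (We take $W_n=0$ on the discarded set.) The integral is at least $1-\sigma^2E_n-A_n$. Now \eqref{goal} follows from \eqref{twobounds} and $a\le|a_{qn}|\le2a$.
\end{proof}

\section{Zero estimate auxiliaries}
We need a zero estimate of the kind introduced by Masser \cite{Masser}. In the usual statements the side of the box of points grows at least linearly with the dimension. That would be too costly here, and we replace it by a power of a logarithm.

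For a subtorus $G$ of $(\CC^\times)^r$, let $\deg G$ be the degree of its closure in the Segre embedding of $(\mathbb P^1)^r$. The full torus has degree $r!$. The next lemma is Philippon's multiplicity estimate at a single point \cite[Th\'eor\`eme 2.1]{Phil}; see also \cite[Chapter 8]{Wald}. The constant attached to the embedding is $1$, since the group law is bilinear.

\begin{lemma}\label{philippon}
Let $G$ be a subtorus of $(\CC^\times)^r$, let $\mathfrak a$ be a complex subspace of $\Lie G$, and let $T$ be a positive integer. Let $Q$ be a polynomial of degree at most $1$ in each variable which is not identically zero on $G$. Suppose that $Q\circ\exp$ vanishes to order greater than $rT$ at the origin of $\mathfrak a$. Then there is a subtorus $G'\subsetneq G$ such that
\[
\binom{T+\ell}{\ell}\deg G'\le\deg G,\qquad\text{where }\ell=\dim\mathfrak a/(\mathfrak a\cap\Lie G').
\]
\end{lemma}

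\begin{lemma}\label{interpolation}
Let $u_1,\dots,u_r$ lie in a finite-dimensional complex vector space $E$, with $r\ge2$, and let $1\le g\le r$. There is a subspace $H$ with $\dim H\le g/2$ such that every function on the image of $\{\sum y_nu_n:y\in\{0,1\}^r\}$ in $E/H$ is the restriction of a polynomial of degree at most $r^{6r/g}-1$.
\end{lemma}
\begin{proof}
Put $R=\lceil r^{2r/g}\rceil$ and $T=rR$, so that $rT\le r^{6r/g}-1$. For a subspace $H$, let $\mathfrak a_H$ be the image of $(E/H)^*$ under $\xi\mapsto(\xi(u_n))_{n\le r}$. Consider the pairs $(H,G)$, with $G$ a subtorus, such that
\[
\mathfrak a_H\subset\Lie G,\qquad R^{\dim H}\deg G\le r!.
\]
The zero subspace and the full torus form such a pair. Choose a pair with $\dim G$ minimal. The inequality gives $\dim H\le g/2$.

Suppose that interpolation in degree $rT$ fails. Then there are vectors $y\in\{0,1\}^r$ whose images $\sum y_nu_n$ in $E/H$ are distinct, and numbers $c_y$, not all zero, such that $\sum_yc_yf(\sum y_nu_n)=0$ for all polynomials $f$ on $E/H$ of degree at most $rT$. For $Q=\sum c_yX^y$, the restriction of $Q\circ\exp$ to $\mathfrak a_H$ is $\sum_yc_y\exp\xi(\sum y_nu_n)$. This function is non-zero and vanishes to order greater than $rT$.

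Take $G'$ and $\ell$ from Lemma~\ref{philippon}. The $\xi\in(E/H)^*$ that map into $\Lie G'$ form a subspace $(E/H')^*$ with $\dim H'=\dim H+\ell$. Since $\ell\le r$, we have $\binom{T+\ell}\ell\ge R^\ell$. So $(H',G')$ is one of our pairs, contrary to minimality.
\end{proof}

We shall use three standard facts on affine varieties. If a subset of $\CC^k$ is defined by equations of degree at most $D$, then the degrees of its irreducible components add up to at most $D^k$. A linear projection does not increase the degree. Finally, the polynomials of degree at most $t$, restricted to an irreducible variety $V$ of dimension $d$, form a space of dimension at most $(t+1)^d\deg V$ \cite{Chardin}.

\begin{proposition}\label{zero}
Let $z_1,\dots,z_m$ generate a subgroup $\Gamma$ of a finite-dimensional complex vector space $E$. Let $D\ge2$, and let $L>\log_2m$ be an integer. Suppose that, for every subspace $H$, the image of $\Gamma$ in $E/H$ has $\ZZ$-rank at least
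\[
4L(\log_2D)\dim E/H.
\]
Then no non-zero polynomial on $E$ of degree at most $D$ vanishes at all the points $\sum y_nz_n$ with integers $0\le y_n\le24L^4$.
\end{proposition}
\begin{proof}
Write $z(y)=\sum y_nz_n$ and $C_i=z(\{0,\dots,i\}^m)$. Let $Z_i$ be the common zero set of the polynomials of degree at most $D$ that vanish on $C_i$. Then $Z_i\subset Z_i+C_1\subset Z_{i+1}$. We must show that $Z_{24L^4}=E$.

\textbf{Claim.} Let $\V\subset Z_i$ be an irreducible variety that is invariant under translation by a subspace $H_0\ne E$, and let $r$ be the rank of $\Gamma$ modulo $H_0$. Then $Z_{i+24L^3}$ contains an irreducible variety that is invariant under a subspace modulo which $\Gamma$ has rank at most $r/2$.

We start from $\V=H_0=\{0\}$. After at most $L$ applications of the claim the rank is $0$, and then the subspace is $E$ by hypothesis. So it is enough to prove the claim.

Put $k=\dim E/H_0$. The hypothesis gives $r\ge4k$ and $D^k\le2^{r/(4L)}$. Renumber so that $z_1,\dots,z_r$ are $\ZZ$-independent modulo $H_0$. For non-empty $A\subset\{0,1\}^r$, put
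\[
H_A=H_0+\spn_\CC z(A-A),\qquad g=\dim(\V+H_A)-\dim\V\le k.
\]
Begin with $A=\{0,1\}^r$. We show that, as long as $g\ge1$, one of two moves is possible:
\begin{enumerate}
\item[(a)] replace $A$ by a subset of size at least $2^{-r/(2L)}|A|$, so that $g$ becomes at most $g/2$;
\item[(b)] replace $i$ by $i+1$, and $\V$ by an irreducible $H_0$-invariant variety in $Z_{i+1}$, so that $g$ decreases by at least $g/(24L^2)$.
\end{enumerate}

Let $W\supset H_0$ be the tangent space to $\V$ at a general point. By generic smoothness, $\dim(\V+H_{A'})=\dim(W+H_{A'})$ for each of the finitely many sets $A'$. Apply Lemma~\ref{interpolation} to $z_1,\dots,z_r$ in $E/W$. It gives a subspace $H\supset W$ with $\dim H/W\le g/2$. If $z(A)$ meets at most $2^{r/(2L)}$ cosets of $H$, we keep the part $A'$ of $A$ that maps to the most popular coset. Then $H_{A'}\subset H$, and this is move (a).

Suppose instead that $z(A)$ meets more than $2^{r/(2L)}$ cosets. Project $z(A)$ along $H_0$ onto a complement $E_0$ of $H_0$. Let $X\subset E_0$ be the common zero set of the polynomials of degree at most $D$ that vanish on this projection. Then $X$ lies in a coset of $H_A$. Also $\V+X\subset Z_{i+1}$. Indeed, a polynomial $Q$ of degree at most $D$ that vanishes on $C_{i+1}$ vanishes on $\V+C_1$, so for $x\in\V$ the polynomial $Q(x+\cdot)$ vanishes on the projection of $z(A)$, and hence on $X$.

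Choose a component $V$ of $X$ whose image in $E/W$ has the largest dimension, say $d$. The image of $z(A)$ in $E/H$ lies on a union of varieties of dimension at most $d$ and total degree at most $D^k$. By the interpolation property,
\[
2^{r/(2L)}\le D^kr^{6rd/g}\le2^{r/(4L)}\,2^{6Lrd/g}.
\]
Thus $d\ge g/(24L^2)$. The closure $\V'$ of $\V+V$ is irreducible and $H_0$-invariant. The differential of the addition map shows that $\dim\V'\ge\dim\V+d$. On the other hand $\dim(\V'+H_A)=\dim(\V+H_A)$, because $V$ lies in a coset of $H_A$. This is move (b).

At the start $g<2^L$. So we reach $g=0$ after at most $L$ moves (a) and $24L^3$ moves (b). Then $\V$ is $H_A$-invariant and $|A|\ge2^{r/2}$. An affine subspace of $\QQ^r$ of dimension $j$ contains at most $2^j$ points of $\{0,1\}^r$, so $A-A$ has rank at least $r/2$. Hence $\Gamma$ has rank at most $r/2$ modulo $H_A$, which proves the claim.
\end{proof}

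\section{Approximate relations between square roots}

\begin{proof}[Proof of Theorem~\ref{roots}]
Suppose that the sets $B_j$ exist. Then $s_0\ge N^\delta$, and $s:=s_h$ satisfies $s_0\sqrt N\le s\le2N^{3/2}$. Take variables $(X_n)_{n\in S}$ and put $\alpha=\sum_n\sqrt n\,X_n$. By assumption there are linear forms $\ell_{j,b}$, for $b\in B_j$, with coefficients in $\{-1,0,1\}$, such that every coefficient of
\[
\alpha-\alpha_j,\qquad\text{where }\alpha_j=\sum_{b\in B_j}b\,\ell_{j,b},
\]
has absolute value at most $e^{-s_j}$.

For $y\in\QQ^S$ put $x(y)=(y_n/\sqrt n)_n$. Let $\mathcal G$ be the Galois group of $\QQ(\sqrt n:n\in S)$, and write $\sigma\sqrt n=\chi_n(\sigma)\sqrt n$ for $\sigma\in\mathcal G$. The $\chi_n$ are distinct characters of $\mathcal G$. We have $\sigma x(y)=x(y^\sigma)$, where $y^\sigma=(\chi_n(\sigma)y_n)_n$.

\medskip
\noindent\textit{Passing to a subset.} Let $D=N^2$, $L=\lfloor\log_2(2N)\rfloor+1$ and $J=4L\log_2D$. Put $z(y)=(\ell_{j,b}(x(y)))_{j,b}$. For a subspace $\mathcal M$ of $\QQ^S$, define
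\[
\Phi(\mathcal M)=\dim_\QQ\mathcal M-J\dim_\CC\spn_\CC z(\mathcal M).
\]
We have $\Phi(\mathcal M+\mathcal M')+\Phi(\mathcal M\cap\mathcal M')\ge\Phi(\mathcal M)+\Phi(\mathcal M')$, so $\Phi$ has a unique largest maximizer $\mathcal M_0$. As in Faltings and W\"ustholz \cite{FW}, uniqueness gives Galois invariance. Indeed, the maps $y\mapsto y^\sigma$ preserve $\Phi$, so they preserve $\mathcal M_0$. Since the $\chi_n$ are distinct, $\mathcal M_0=\QQ^{S_0}$ for some $S_0\subset S$. This set is non-empty, because
\[
\Phi(\mathcal M_0)\ge\Phi(\QQ^S)\ge|S|-J(h+1)N^{-\delta}|S|>0.
\]

Let $E=\spn_\CC z(\mathcal M_0)$. For a subspace $H\subset E$, put $\mathcal M=\{y\in\mathcal M_0:z(y)\in H\}$. From $\Phi(\mathcal M)\le\Phi(\mathcal M_0)$ we get $\dim\mathcal M_0/\mathcal M\ge J\dim E/H$. Thus $z(\ZZ^{S_0})$ satisfies the hypothesis of Proposition~\ref{zero}.

From now on we keep only the variables $X_n$ with $n\in S_0$, and restrict all the forms accordingly. The space $E$ is the image of $\CC^{S_0}$ under the forms $\ell_{j,b}$. So Proposition~\ref{zero} says:
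\begin{itemize}
\item[($\ast$)] If $Q\ne0$ is a polynomial of degree at most $D$ in the $X_n$ which can be written as a polynomial in the $\ell_{j,b}$, then $Q(x(y))\ne0$ for some $y\in\{0,\dots,24L^4\}^{S_0}$.
\end{itemize}

\noindent\textit{Separating the scales.} Go through the forms $\ell_{j,b}$ in order of increasing $j$, and keep those that are not in the span of the earlier ones. Let $\Lcal_j$ be the set kept at stage $j$, let $k_j=|\Lcal_j|\le|B_j|$, and let $U_j$ be the real span of $\Lcal_j$.

For $j\ge1$, the form $\alpha_j-\alpha_{j-1}$ has coefficients at most $2e^{-s_j/2}$ in absolute value. It lies in $U_0\oplus\dots\oplus U_j$, whose dimension $k$ is at most $2N^{-\delta}s_j$. By Cramer's rule, its coordinates in the basis $\Lcal_0\cup\dots\cup\Lcal_j$ are at most $2\,k!\,e^{-s_j/2}=e^{-s_j/2+o(s_j)}$ in absolute value. Summing over $j$, we obtain
\begin{equation}\label{gammas}
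\alpha_h=\gamma_0+\dots+\gamma_h,\qquad\gamma_j\in U_j,\qquad\|\gamma_0\|\le N^2,\qquad\|\gamma_j\|\le e^{-s_j/3}\quad(j\ge1).
\end{equation}

Put $\nu=\lceil48L^4\sqrt{2N}\rceil$, $d_0=2\nu+1$, and $d_j=3s/s_j$ for $j\ge1$. Note that $d_0\log N=o(s)$. Expand $\prod_{k=-\nu}^\nu(\gamma_0+\dots+\gamma_h-k)$ in monomials in the $\gamma_j$, and delete every monomial in which some $\gamma_j$ with $j\ge1$ has exponent greater than $d_j$. Call the result $R$. It has degree at most $d_j$ in the forms of $\Lcal_j$ for each $j$. By \eqref{gammas}, the deleted terms have total norm at most $e^{-s}(N^2+h+\nu)^{d_0}$. Since also $\|\alpha-\alpha_h\|\le2Ne^{-s}$, we have
\begin{equation}\label{R}
\Bigl\|R-\prod_{k=-\nu}^\nu(\alpha-k)\Bigr\|\le e^{-s+o(s)}.
\end{equation}
In particular $\|R\|\ge1/2$.

\medskip
\noindent\textit{The auxiliary polynomial.} Put $D_j=10(h+1)d_j|B_j|$. The bounds $|B_j|\le N^{-\delta}s_j$ and $s_0\sqrt N\le s$ give
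\begin{equation}\label{degree}
D_*:=D_0+\dots+D_h\le sN^{-\delta+o(1)}\le D.
\end{equation}
Let $\Pcal$ be the real span of the monomials in $\Lcal_0\cup\dots\cup\Lcal_h$ that have degree at most $D_j$ in $\Lcal_j$ for each $j$. These monomials are linearly independent. They have integer coefficients and norm at most $(2N)^{D_*}=e^{o(s)}$, and their number is
\[
M=\prod_j\binom{D_j+k_j}{k_j}\le(2N+1)^{D_*}=e^{o(s)}.
\]
Define $\Pcal'$ in the same way with $D_j-d_j$ in place of $D_j$. Then $R\Pcal'\subset\Pcal$ and
\[
\frac{\dim\Pcal'}M\ge\prod_j\Bigl(1-\frac{d_j}{D_j}\Bigr)^{k_j}\ge\frac9{10}.
\]

There are at least $e^{sM/8}$ combinations of our monomials with integer coefficients in $[0,e^{s/8}]$. In the normed quotient $\Pcal/R\Pcal'$, of dimension at most $M/10$, they lie in a ball of radius $e^{s/8+o(s)}$. This ball is covered by $e^{(9/80+o(1))sM}$ balls of radius $e^{-s}$. As $9/80<1/8$, two combinations fall in the same small ball. Their difference is a non-zero $Q\in\Pcal$ with integer coefficients such that, for some $f\in\Pcal'$,
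\begin{equation}\label{Q}
\|Q\|\le e^{s/8+o(s)},\qquad\|Q-Rf\|\le2e^{-s}.
\end{equation}

Mahler's measure is multiplicative, and for a polynomial $F$ of degree $d$ in at most $2N$ variables it lies between $(2N+1)^{-d}\|F\|$ and $\|F\|$. Hence $\|R\|\,\|f\|\le(2N+1)^{D_*}\|Rf\|$, and so
\begin{equation}\label{f}
\|f\|\le e^{s/8+o(s)}.
\end{equation}

\noindent\textit{The conjugates.} Choose $y$ as in ($\ast$). The coordinates of $x(y^\sigma)$ are at most $24L^4$ in absolute value. So a polynomial of degree at most $D_*$ is bounded there by $e^{o(s)}$ times its norm. In particular $|\sigma Q(x(y))|\le e^{s/8+o(s)}$ for all $\sigma\in\mathcal G$.

Now
\[
\alpha(x(y^\sigma))=\sum_n\chi_n(\sigma)y_n
\]
is a rational integer. By orthogonality, its mean square over $\mathcal G$ is $\sum y_n^2\le\nu^2/4$. So it lies in $[-\nu,\nu]$ for at least three quarters of the $\sigma$. For these $\sigma$ the product in \eqref{R} vanishes at $x(y^\sigma)$, and \eqref{R}, \eqref{Q} and \eqref{f} give $|\sigma Q(x(y))|\le e^{-7s/8+o(s)}$. Therefore
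\[
\frac1{|\mathcal G|}\sum_{\sigma\in\mathcal G}\log|\sigma Q(x(y))|\le-\frac{5s}8+o(s).
\]

Let $\Pi$ be the product of the primes up to $N^{\delta/2}$. Every $n\in S_0$ divides $\Pi$, so $\Pi^{D_*}Q(x(y))$ is a non-zero algebraic integer. By \eqref{degree}, $D_*\log\Pi=o(s)$. Thus this algebraic integer has norm of absolute value less than $1$, which is impossible.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{general}]
We may assume that $0<\kappa<\kappa_0$. Write $G_Y(t)$ for the real part in the statement. Suppose that $G_Y(t)\le C(\log Y)^\kappa$ for all large $Y$ and all $t\in[Y,7Y]$. Let $\delta=(\kappa_0-\kappa)/10$, and take a large $N$ satisfying condition ii with $\epsilon=\delta/2$.

Put $\Lambda=2\sqrt{qN}$. For $Y\ge\Lambda$, the convolution of $G_Y$ with the Fej\'er kernel $\sin^2(\pi\Lambda u)/(\pi^2\Lambda u^2)$ is
\[
F(t)=\re\sum_{m<4qN}a_me(t\sqrt m),\qquad a_m=\frac{b_m}{m^{3/4}}\Bigl(1-\frac{\sqrt m}\Lambda\Bigr).
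\]
The kernel is a probability density with mass $O(1/Y)$ outside $[-Y,Y]$, and $G_Y\ll Y^{2/3}$ on $\RR$. So there is a constant $C'$ such that
\begin{equation}\label{upper}
F(t)\le C's^\kappa\qquad\text{for }s\ge N^\delta\text{ and }2e^{4s}\le t\le6e^{4s}.
\end{equation}

Sort the integers in condition ii according to the dyadic size of $|a_{qn}|$. We find $a\ge N^{-3/4-\delta}$ and a set $S_*\subset(N,2N]$ of at least $2N^{1-\delta}$ squarefree $N^{\delta/2}$-smooth integers, with $a\le|a_{qn}|\le2a$ on $S_*$.

Take $s_0=N^{(1+\sqrt5)/4}$, and define $s_j$ and $h$ as in Theorem~\ref{roots}. The choice of $\kappa_0$ gives
\[
s_0^{1-2\kappa_0}=\sqrt N=(s_0\sqrt N)^{2\kappa_0}.
\]
Hence the integers $K_j=\lceil s_j^{2\kappa_0}N^{1/2-3\delta}\rceil$ satisfy
\begin{equation}\label{Kj}
N^\delta\le K_j\le N^{-\delta}\min(s_j,N^{1-\delta})\qquad(0\le j\le h).
\end{equation}

For each $j$, choose a maximal family of disjoint $K_j$-element subsets of $S_*$, each having $e^{-s_j}$-dissociated square roots. Let $S_j$ be the union of this family. If $|S_j|\ge N^{1-2\delta}$, then Proposition~\ref{resonance} and \eqref{upper} give
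\[
C's_j^\kappa+1\ge N^{-3/4-2\delta}\sqrt{K_jN^{1-2\delta}}\ge s_j^{\kappa_0}N^{-9\delta/2}.
\]
This is false for large $N$, since $s_j^{\kappa_0-\kappa}\ge N^{8\delta}$. So $|S_j|<N^{1-2\delta}$ for all $j$, and $S=S_*\setminus\bigcup_jS_j$ has at least $N^{1-\delta}$ elements.

Let $B_j$ be a maximal $e^{-s_j}$-dissociated subset of $\{\sqrt n:n\in S\}$. It is non-empty, and it $e^{-s_j}$-spans $\sqrt n$ for every $n\in S$. The maximality of the family chosen above gives $|B_j|<K_j$. In view of \eqref{Kj}, this contradicts Theorem~\ref{roots}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $X\asymp x$, the truncated Vorono\"i formulas (see \cite[Chapters 3 and 13]{Ivic} and \cite[Chapter 1]{Jutila}) give
\begin{align*}
\frac{P(x)}{x^{1/4}}&=-\frac1\pi\sum_{n\le X}\frac{r(n)}{n^{3/4}}\cos\Bigl(2\pi\sqrt{nx}+\frac\pi4\Bigr)+O(1),\\
\frac{\Delta(x)}{x^{1/4}}&=\frac1{\pi\sqrt2}\sum_{n\le X}\frac{\tau(n)}{n^{3/4}}\cos\Bigl(4\pi\sqrt{nx}-\frac\pi4\Bigr)+O(1).
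\end{align*}
The second formula also holds for $x^{1/4-k/2}\sum_{n\le x}a(n)$, with $\lambda(n)=a(n)n^{-(k-1)/2}$ in place of $\tau(n)$. Take $t=\sqrt x$, $t=2\sqrt x$ and $t=2\sqrt{x/M}$ in cases (a), (b) and (c) respectively. In each case the normalized error term equals $G_Y(t)+O(1)$ for $t\in[Y,7Y]$, for a suitable sequence $(b_n)$. We apply Theorem~\ref{general} to $(b_n)$ and to $(-b_n)$. Condition i holds by the divisor bound and Deligne's theorem.

For condition ii, it is enough to find a set of primes of positive lower relative density such that $|b_{qn}|\gg_j1$ whenever $n$ is a product of $j$ distinct primes from the set. Indeed, fix $j>2/\epsilon$. The primes of the set up to $y$ give $y^{j-o(1)}$ such products, all at most $y^j$. Some dyadic interval $(N,2N]$ contains $y^{j-o(1)}$ of them. Then $N=y^{j-o(1)}$, and condition ii follows.

In case (a), take $q=1$ and the primes $p\equiv1\pmod4$.

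In case (b), take $q=1$ and the primes with $|\lambda(p)|\ge1/2$. They have positive lower density, because $|\lambda(p)|\le2$ and $\lambda(p)^2$ has mean value $1$ on the primes \cite{Rankin}.

In case (c), we have
\[
b_m=\frac{e^{-i\pi/4}M^{3/4}}{\pi\sqrt2}\sum_{\substack{a|M\\(M/a)|m}}\frac{c_a}a\,\tau\Bigl(\frac{ma}M\Bigr).
\]
Let $a_0$ be the largest $a$ with $c_a\ne0$. Take $q=M/a_0$ and the primes not dividing $M$. If $\gcd(n,M)=1$, then $(M/a)\,|\,qn$ implies $a_0|a$. So only $a=a_0$ contributes to $b_{qn}$, which is therefore a non-zero constant multiple of $\tau(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conv}]
Let $M_1$ and $M_2$ be the periods, and put $g=f_1\ast f_2\ast\mu\ast\mu$. Aymone's identity \cite[Theorem 1.4]{Aymone}, also used in \cite{AMRS}, states that for large $x$
\[
\sum_{n\le x}(f_1\ast f_2)(n)=\sum_{a|M_1M_2}g(a)\Delta(x/a).
\]
Since $g(1)=1$, Theorem~\ref{main}(c) applies with $c_a=\re g(a)$.
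\end{proof}

\end{document}
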